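# Bulk universality and the rate (log n)/n for random matrices from codes of dual distance five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sample $p\asymp n$ codewords from a code of length $n$ and dual distance at least 5, and form their Gram matrix. Its spectral distribution was known to approach the Marchenko–Pastur law at rate $n^{-1/4+\varepsilon}$. We prove the rate $(\log n)/n$. We also prove that at every fixed bulk energy the individual eigenvalues converge to the sine process, as they do for Gaussian matrices. Both statements fail for dual distance 4. The proofs use only a variance bound for quadratic forms, so they also cover spherical and projective designs and isotropic log-concave vectors.

## 1. Introduction

Let $\mathbb F=\mathbb R$ (with $\beta=1$) or $\mathbb F=\mathbb C$ (with $\beta=2$). Let $x_1,\dots,x_p$ be independent copies of a random vector $x\in\mathbb F^n$, and put
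$$S=\sum_{l=1}^p x_lx_l^*,\qquad y=p/n .$$
The eigenvalues $\lambda_1,\dots,\lambda_n$ of $S$ agree, apart from zeros, with those of the Gram matrix $(x_l^*x_{l'})$.

The main example is $x=n^{-1/2}\psi(c)$. Here $c$ is a uniform codeword of a linear code over a finite field, and the standard additive character $\psi$ is applied to each coordinate. We write $d^\perp$ for the dual distance of the code.

The Marchenko–Pastur law $\nu_y$ has an atom $(1-y)_+$ at $0$ and density
$$\varrho_y(\lambda)=\frac{\sqrt{(\lambda_+-\lambda)(\lambda-\lambda_-)}}{2\pi\lambda}\quad\text{on }(\lambda_-,\lambda_+),\qquad \lambda_\pm=(1\pm\sqrt y)^2 .$$
For $z\in\mathbb C^+$, its Stieltjes transform $w=\mathfrak m_y(z)$ is the unique solution in $\mathbb C^+$ of
$$z=-\frac1w+\frac{y}{1+w}.\tag{1}$$

### 1.1 Previous results

**Codes.** Babadi and Tarokh [2] proved convergence to the Marchenko–Pastur law for large dual distance. Xia and Xiong [22] showed that $d^\perp\ge5$ suffices, with rate $\log\log n/\log n$. Chan, Tarokh and Xiong [8] obtained the rate $n^{-1/4+\varepsilon}$ and asked which dual distance guarantees the optimal exponent $-1$. The exponent $-1/4$ is still the one obtained in the 2026 paper [7], which lists the true rate as open.

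**Independent entries.** Here the rate $n^{-1+\varepsilon}$ and bulk universality are known under moment assumptions [5, 17, 19].

**Dependent coordinates.** Bao and Xu [4] proved eigenvalue rigidity for log-concave vectors. Fan, Ma, Paquette and Wang [13] and Ma and Misiakiewicz [16] proved optimal local laws, and Chen and Lyu [9] proved the Tracy–Widom law. The last three papers assume that quadratic forms concentrate at the optimal scale outside events of probability $O(n^{-D})$, for every $D$. Every code of polynomial size violates this assumption, as one sees from the projection onto one codeword. None of these papers proves bulk universality. To my knowledge it was unknown for codes of any bounded dual distance, and for general log-concave vectors.

### 1.2 New results

Identify $\mathbb F^n$ with $\mathbb R^d$, where $d=\beta n$. Our only assumption is that, for every real symmetric $d\times d$ matrix $A$,
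$$\mathbb E\,x^TAx=\frac{\operatorname{tr}A}{d},\qquad \operatorname{Var}(x^TAx)\le \frac{K\|A\|_F^2}{d^2}.\tag{Q}$$

**Theorem 1 (bulk universality).** *Assume (Q) with $K$ fixed. Let $n\to\infty$ and $p/n\to y_\infty\in(0,\infty)$. Fix $E$ with $(1-\sqrt{y_\infty})^2<E<(1+\sqrt{y_\infty})^2$. Then*
$$\sum_j\delta_{\,n\varrho_y(E)(\lambda_j-E)}$$
*converges in distribution, in the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity one. All its correlation measures converge vaguely as well.*

The limit is the GOE bulk process for $\beta=1$ and the GUE bulk process for $\beta=2$.

**Theorem 2 (rate).** *Assume (Q). For every $D>0$ there is $C=C(K,D)$ such that, for all $n\ge1$ and $p\ge2$,*
$$\mathbb P\Big(\sup_{E\in\mathbb R}\big|\#\{j:\lambda_j\le E\}-n\nu_y((-\infty,E])\big|>C\log p\Big)\le p^{-D}.$$

Theorem 2 requires no relation between $p$ and $n$.

**Corollary 3.** *Both theorems hold for all linear codes with $d^\perp\ge5$, with $\beta=1$ in characteristic two and $\beta=2$ otherwise. In particular, for $2\le p\le n$, the spectral distribution of the $p\times p$ Gram matrix is within Kolmogorov distance $C_D(\log p)/p$ of the law with density $\varrho_y/y$, with probability at least $1-p^{-D}$.*

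*Proof.* If $d^\perp\ge5$, any four coordinates of $c$ are independent and uniform. In characteristic two, $\psi(c_i)$ is a uniform sign. Otherwise it is a centered unit vector in $\mathbb R^2$ with covariance $I/2$. Condition (Q) involves only moments of degree at most four, so it can be checked as if all the $c_i$ were independent. It therefore holds with an absolute constant $K$. ∎

This answers the question of [8]: dual distance 5 already gives the optimal exponent. The Kolmogorov distance is always at least $1/(2p)$. We do not prove a logarithmic lower bound, but $(\log n)/n$ is the true order even for the GUE [10].

**Sharpness.** First-order Reed–Muller codes have $d^\perp=4$. Their vectors are, up to sign, members of one orthonormal basis. So $S$ has integer eigenvalues and both theorems fail.

The restriction to the bulk is also needed. The dual of a binary double-error-correcting BCH code has $d^\perp=5$ and $(n+1)^2$ words. For $y_\infty<1$, a word is drawn twice with probability tending to $1-e^{-y_\infty^2/2}$. The Gram matrix is then singular although $\lambda_->0$. Theorem 1 nevertheless applies to this ensemble, which uses only $2p\log_2(n+1)$ random bits.

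**Other examples.** Condition (Q) holds in each of the following cases:

- nonlinear codes of dual distance at least 5;
- real four-wise independent standardized entries with bounded fourth moments, scaled by $n^{-1/2}$;
- spherical 4-designs;
- complex projective 2-designs, such as complete sets of mutually unbiased bases, after multiplication by a uniform phase (which does not change $S$);
- real isotropic log-concave vectors scaled by $n^{-1/2}$, for which (Q) follows from Letwin's inequality $\operatorname{Var}(X^TAX)\le C\|A\|_F^2$ [15, Theorem 1.2].

### 1.3 Method and external inputs

Section 2 adds the vectors one at a time and follows the Stieltjes transform along a characteristic of (1). This is a discrete form of the method of characteristics [21]. Adding rank-one terms while moving the spectral parameter also recalls the barrier method of [18]. Each increment is deterministically bounded, which lets a variance bound produce exponential tails.

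For Theorem 1 the main task is to show that a fresh vector has Gaussian overlaps with the bulk eigenvectors. Four-wise independence gives no central limit theorem in a general delocalized direction. Section 3 proves one in every *unpredictable* random direction, using Eldan's stochastic localization [12] in its Gaussian channel form [11]. Section 4 shows by an information argument that bulk eigenvectors are unpredictable. Backhausz and Szegedy [3] used entropy, in a different way, to prove Gaussianity of eigenvectors of regular graphs. Section 5 replaces one vector by a Gaussian vector and derives the loop equations.

Theorem 2 is proved from scratch. Theorem 1 uses two external results. The first is a special case of the convergence criterion of Bourgade and Huang.

**Theorem A** ([6, Theorem 1.9]). *Let $\beta\in\{1,2\}$ and $\sigma_n(\zeta)=c_n+\sum_{j\le n}(\xi_j-\zeta)^{-1}$, where $c_n\in\mathbb R$ and the $\xi_j$ are random real points. Suppose that for each $k\ge0$, locally uniformly in $\zeta,\zeta_1,\dots,\zeta_k\in\mathbb C\setminus\mathbb R$,*
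$$\mathbb E\Big[\Big(\sigma_n(\zeta)^2+1+\big(\tfrac2\beta-1\big)\sigma_n'(\zeta)\Big)\prod_{i}\sigma_n(\zeta_i)+\frac2\beta\sum_i\partial_{\zeta_i}\frac{\sigma_n(\zeta)-\sigma_n(\zeta_i)}{\zeta-\zeta_i}\prod_{j\ne i}\sigma_n(\zeta_j)\Big]\to0 .$$
*Then $\sum_j\delta_{\xi_j}$ converges in distribution to $\mathrm{Sine}_\beta$ with intensity $1/\pi$.*

The second is a special case of a theorem of Tikhomirov.

**Theorem B** ([20]). *Let $X_1,\dots,X_N$ be i.i.d. centered vectors in $\mathbb R^d$ with identity covariance, where $N\ge2d$. Suppose $\mathbb E\langle X_1,v\rangle^4\le B$ for all unit vectors $v$. Then, with probability at least $1-1/d$,*
$$\Big\|\frac1N\sum_i X_iX_i^T\Big\|\le C_B\Big(1+\frac1N\max_i\|X_i\|^2\Big).$$

### 1.4 Preliminaries

Multiplying each $x_l$ by an independent sign changes neither $S$ nor (Q). We therefore assume $\mathbb Ex=0$. For complex $n\times n$ matrices $A$ and $v\in\mathbb C^n$, condition (Q) gives
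$$\mathbb E\,x^*Ax=\frac{\operatorname{tr}A}n,\qquad \mathbb E\Big|x^*Ax-\frac{\operatorname{tr}A}{n}\Big|^2\le \frac{C\|A\|_F^2}{n^2},\qquad \mathbb E|x^*v|^4\le \frac{C\|v\|^4}{n^2}.\tag{2}$$

If $p=O(n)$, then $\|S\|$ is tight. To see this, apply Theorem B to $N=\max(p,2d)$ copies of $\sqrt d\,x$, and use $\mathbb P(\max_{l\le N}\|x_l\|^2>1+t)\le NK/(dt^2)$. In the complex case also use $|x^*v|^2=\langle x,v\rangle^2+\langle x,iv\rangle^2$, where $\langle\cdot,\cdot\rangle$ is the real inner product.

A *Herglotz function* is a holomorphic function $f$ on $\mathbb C^+$ with $\operatorname{Im}f\ge0$. It satisfies the Schwarz–Pick inequality
$$|f'(z)|\le \operatorname{Im}f(z)/\operatorname{Im}z.\tag{3}$$
Integrating (3) gives
$$|f(it)|\le b\,|f(ibt)|\quad(b\ge1),\qquad |f(\zeta)-f(i)|\le C_\zeta\operatorname{Im}f(i),\tag{4}$$
with $C_\zeta$ locally bounded on $\mathbb C^+$.

## 2. Adding one vector at a time

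Let $S_k=\sum_{l\le k}x_lx_l^*$ and $m_k(z)=n^{-1}\operatorname{tr}(S_k-z)^{-1}$. Let $\mathbb E_k$ denote conditional expectation given $\mathcal F_k=\sigma(x_1,\dots,x_k)$. In §§2.1–2.2, constants depend only on $K$.

### 2.1 One step

Fix $z\in\mathbb C^+$ and set
$$w=\mathfrak m_y(z),\qquad \rho=\operatorname{Im}w,\qquad h=\frac1{n(1+w)},\qquad \theta=\frac{\rho^2}{|1+w|^2}\le1,$$
$$z_k=-\frac1w+kh,\qquad \eta_k=\operatorname{Im}z_k,\qquad N_k=n\rho\eta_k .$$
Then
$$z_p=z,\qquad m_0(z_0)=w,\qquad N_{k+1}=N_k-\theta,\qquad |h|/\eta_k=\sqrt\theta/N_k .$$
We follow three quantities:
$$V_k=n\eta_k\big(m_k(z_k)-w\big),\qquad W_k=n\eta_k^2\,m_k'(z_k),$$
$$\Theta_k=\sum_j\arg(\lambda_j(S_k)-z_k)+n\arg w-k\Big(\arg(1+w)-\operatorname{Im}\frac w{1+w}\Big).$$
All arguments are principal. Note that $V_0=\Theta_0=0$.

Call a random variable $\xi$ a *noise term* at step $k$ if
$$|\xi|\le C,\qquad |\mathbb E_k\xi|+\mathbb E_k|\xi|^2\le C\theta/N_k .$$

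**Lemma 4.** *There is a constant $N_*$ with the following property. If $N_p\ge N_*$ and $k<p$, then on the event $|V_k|\le N_k/4$,*
$$\begin{aligned}V_{k+1}&=(1-\theta/N_k)(1+\alpha_k)V_k+\text{noise},\\ W_{k+1}&=(1-\theta/N_k)^2W_k+\gamma_k+\text{noise},\\ \Theta_{k+1}&=\Theta_k+\kappa_k+\text{noise}.\end{aligned}$$
*Here $\alpha_k,\gamma_k,\kappa_k$ are $\mathcal F_k$-measurable and*
$$|\alpha_k|\le\frac{\theta}{N_k}\min\Big(1+\frac{3|V_k|}{N_k},\,\frac{2|W_k|}{N_k}\Big),\qquad |\gamma_k|\le \frac{C\theta}{N_k}\Big(|V_k|+\frac{|W_k|^2}{N_k}\Big),\qquad |\kappa_k|\le\frac{C\theta|V_k|^2}{N_k^2}.$$

*Proof.* Write $m,\eta,N$ for $m_k,\eta_k,N_k$. We have $|m(z_k)-w|=\rho|V_k|/N\le\rho/4$. By (3), for a small absolute $c>0$, the following bounds hold on the disc $|\zeta-z_k|\le2c\eta$:
$$|m-w|\le\rho/2,\qquad |1+m|\ge|1+w|/2,\qquad \eta|m'|+\eta^2|m''|\le C\rho .$$
Choose $N_*$ so large that $|h|\le c\eta$.

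Put $q(\zeta)=x_{k+1}^*(S_k-\zeta)^{-1}x_{k+1}$. Then $\mathbb E_kq=m$ and $\mathbb E_kq'=m'$. Since $\|(S_k-\zeta)^{-1}\|_F^2=n\operatorname{Im}m(\zeta)/\operatorname{Im}\zeta$, (2) gives on the disc
$$\mathbb E_k|q-m|^2+\eta^2\,\mathbb E_k|q'-m'|^2\le C\rho^2/N.\tag{5}$$

Let $F=q'/(1+q)$ and $F_0=m'/(1+m)$. The Sherman–Morrison formula gives $m_{k+1}=m-F/n$. By (3), both $|F|$ and $|F_0|$ are at most $1/\operatorname{Im}\zeta$, whatever the value of $x_{k+1}$. Now use the exact identity
$$F-F_0=\frac{(q'-m')-F\,(q-m)}{1+m}.$$
Together with (5), it gives $\eta^2\mathbb E_k|F-F_0|^2\le C\theta/N$. Taking its expectation and applying Cauchy–Schwarz gives
$$\eta\,|\mathbb E_k(F-F_0)|=\eta\,\frac{|\mathbb E_k(F-F_0)(q-m)|}{|1+m|}\le \frac{C\theta}N .$$
Thus $\eta(F-F_0)$ is a noise term, uniformly on the disc.

We have $|F_0'|\le C\sqrt\theta/\eta^2$ on the disc. For $|\zeta-z_k|\le c\eta$, Taylor expansion of $m$ and $F_0$ therefore gives
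$$m_{k+1}(\zeta+h)=m(\zeta)+\Phi(\zeta)+\frac{e(\zeta)}{n\eta},\qquad \Phi=hm'-\frac{F_0}n=\frac{m'\,(m-w)}{n(1+w)(1+m)},\tag{6}$$
where $e(\zeta)=-\eta(F-F_0)(\zeta+h)+O(\theta/N)$. The function $e$ is holomorphic and is uniformly a noise term. By Cauchy's formula, $\eta e'(z_k)$ is also a noise term.

Evaluate (6) and its derivative at $z_k$. This gives the first two recursions, with
$$\alpha_k=\frac{m'(z_k)}{n(1+w)(1+m(z_k))},\qquad \gamma_k=(1-\theta/N)^2\,n\eta^2\Phi'(z_k).$$
At $z_k$ we have
$$\eta|m'|=\frac{\rho|W_k|}{N},\qquad \eta|m'|\le\operatorname{Im}m\le\rho\Big(1+\frac{|V_k|}N\Big),\qquad |1+m|\ge|1+w|\Big(1-\frac{|V_k|}N\Big).$$
These give both bounds on $\alpha_k$. The bound on $\gamma_k$ follows from
$$n\Phi'=\frac{m''(m-w)}{(1+w)(1+m)}+\frac{(m')^2}{(1+m)^2}.$$

For the third recursion, use $\det(S_{k+1}-\zeta)=(1+q(\zeta))\det(S_k-\zeta)$. The branch of the argument is fixed by continuity along $S_k+tx_{k+1}x_{k+1}^*$, $0\le t\le1$. Hence the sum of arguments in $\Theta_k$ changes by
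$$\arg(1+q)-\operatorname{Im}\frac{m}{1+w}+O(\theta/N),$$
with $q$ and $m$ evaluated at $z_{k+1}$.

For every $u\ne-1$ we have $|\arg(1+u)|\le\min(\pi,C|u|)$ and $|\arg(1+u)-\operatorname{Im}u|\le C|u|^2$. Taking $u=(q-m)/(1+m)$ and using (5) shows that $\arg(1+q)-\arg(1+m)$ is a noise term. Taking $u=(m-w)/(1+w)$ gives
$$\arg(1+m)-\operatorname{Im}\frac m{1+w}=\arg(1+w)-\operatorname{Im}\frac w{1+w}+O\Big(\frac{\theta(1+|V_k|^2)}{N^2}\Big).$$
This proves the third recursion. ∎

We use the Lyapunov function $f(v)=\exp\sqrt{1+|v|^2}$ on Euclidean space. Its first two derivatives are $O(f)$, and $f(v+\xi)\le e^{|\xi|}f(v)$. So, for an $\mathcal F_k$-measurable vector $v$ and a vector $\xi$ of noise terms, Taylor's formula gives
$$\mathbb E_kf(v+\xi)\le(1+C\theta/N_k)f(v).\tag{7}$$

### 2.2 Proof of Theorem 2

Let $A$ be a large constant. We may assume $n>A^2\log p$, since otherwise the claim is trivial. Fix $E>0$. As $\eta$ runs over $(0,\infty)$, the quantity $n\eta\operatorname{Im}\mathfrak m_y(E+i\eta)$ runs over $(0,n)$. Choose $z=E+i\eta$ so that $N_p=A^2\log p$.

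Let $Z_k=(V_k,\Theta_k)$, and let $\tau$ be the first $k$ with $|Z_k|>A\log p$. For $k<\tau\wedge p$, Lemma 4 applies, and
$$|(1-\theta/N_k)(1+\alpha_k)|\le1+3\theta|V_k|/N_k^2 .$$
By (7),
$$\mathbb E_kf(Z_{k+1})\le f(Z_k)\exp\Big(\frac{C\theta}{N_k}+\frac{C\theta A^2\log^2p}{N_k^2}\Big).$$
Since $N_k=N_p+(p-k)\theta$, we have $\sum_{k<p}\theta/N_k\le1+\log p$ and $\sum_{k<p}\theta/N_k^2\le1/N_p$. Therefore $\mathbb Ef(Z_{\tau\wedge p})\le p^C$, with $C$ independent of $A$. Markov's inequality gives
$$\mathbb P(|Z_p|>A\log p)\le p^{C-A}.\tag{8}$$

Next,
$$\int\log(\lambda-z)\,d\nu_y(\lambda)=-\log w+y\log(1+w)-\frac{yw}{1+w}.$$
Indeed, by (1) both sides have $z$-derivative $-w$, and their difference vanishes as $z\to i\infty$. With $\Delta=\sum_j\delta_{\lambda_j}-n\nu_y$, it follows that
$$\Theta_p=\int\arg(\lambda-z)\,d\Delta,\qquad V_p=\int\frac{\eta}{\lambda-z}\,d\Delta .$$
For real $t$ we have the elementary bound
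$$\Big|\mathbf 1_{t\le0}+\frac1\pi\arg(t-i)+\frac1\pi\frac t{1+t^2}\Big|\le\frac C{1+t^2}.$$
Put $t=(\lambda-E)/\eta$ and integrate against $\Delta$. The integral of $(1+t^2)^{-1}$ against $|\Delta|$ is at most $2N_p+|V_p|$. Hence, outside the event in (8),
$$|\Delta((-\infty,E])|\le C(|Z_p|+N_p)\le CA^2\log p .$$

Finally, choose at most $p$ points that divide $(0,\infty)$ into intervals of $n\nu_y$-mass at most one. Take a union bound over these points, with $A\ge C+D+1$. Monotonicity extends the estimate to all $E$, because $S\succeq0$ has at least $(n-p)_+=n\nu_y(\{0\})$ zero eigenvalues. ∎

### 2.3 Removing the logarithm in the bulk

From now on the hypotheses of Theorem 1 are in force, $n$ is large, and constants may also depend on $y_\infty$ and $E$. We write $\|\cdot\|_r$ for the $L^r$ norm of a random variable. Put
$$s(\zeta)=m_p(E+\zeta/n),\qquad s_*=\mathfrak m_y(E+i0).$$

**Lemma 5.** *Let $G$ be a random Herglotz function and $0<a<1$. Suppose that, for every $r$, $\|G(in)\|_r\le C_r$ and $\mathbb P(|G(it)|>C_0)\le C_rt^{-r}$ for $1\le t\le n^a$. Then, for every $r$, $\|G(it)\|_r\le C_r'$ for $1\le t\le n^{a/2}$.*

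*Proof.* By (4), $\mathbb P(|G(it)|>C_0b)\le C_rb^{-r}$ for $1\le b\le n^{a/2}$ and every $r$. In particular, the event $|G(it)|>C_0n^{a/2}$ has probability $O(n^{-D})$ for every $D$. On that event use $|G(it)|\le n|G(in)|$ and Cauchy–Schwarz. ∎

**Proposition 6.** *For every $r$ and all $1\le t\le n^{1/16}$, we have $\|s(it)-s_*\|_r\le C_r/t$.*

*Proof.* We show that for every $D$, all $b>0$ and all $1\le t\le n^{1/8}$,
$$\mathbb P(|s(it)-s_*|>b/t)\le C_D(e^{-b}+e^{-ct}+n^{-D}).\tag{9}$$
Given (9), Lemma 5 bounds all moments of $s(it)$ for $t\le n^{1/16}$. The proposition then follows by integrating (9) over $b\le t$ and applying Cauchy–Schwarz on the event $|s(it)-s_*|>1$.

To prove (9), we may assume that $t$ exceeds a large constant. Take $z=E+it/n$ in §2.1. Then $\rho\asymp\theta\asymp1$, $N_p\asymp t$ and $|w-s_*|\le Ct/n$.

Start at $k_0=p-\lceil n^{1/4}\rceil$, so that $N_{k_0}\asymp n^{1/4}$. By Theorem 2 and integration by parts, there is an event $\Omega\in\mathcal F_{k_0}$ of probability $1-O(n^{-D})$ on which
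$$|m_{k_0}(\zeta)-\mathfrak m_{k_0/n}(\zeta)|\le \frac{C_D\log n}{n\operatorname{Im}\zeta}\qquad\text{for all }\zeta\in\mathbb C^+ .$$
We have $\mathfrak m_{k_0/n}(z_{k_0})=w$ by (1). Also $\mathfrak m'_{k_0/n}(z_{k_0})=O(1)$, since $z_{k_0}\to E$. Cauchy's estimate gives $|V_{k_0}|+|W_{k_0}|\le C_D\log n$ on $\Omega$.

Now put $Z_k=(V_k,\varepsilon W_k)$. Choose $\varepsilon>0$ small, and then $c_0>0$ much smaller than $\varepsilon$. Suppose $|Z_k|\le c_0N_k$. By Lemma 4, with the second bound on $\alpha_k$, we have $Z_{k+1}=v+\text{noise}$, where $v=(v_1,v_2)$ satisfies
$$|v_1|\le\Big(1-\frac\theta{2N_k}\Big)|V_k|,\qquad |v_2|\le\Big(1-\frac\theta{2N_k}\Big)\varepsilon|W_k|+\frac{C\varepsilon\theta}{N_k}|V_k| .$$
Hence $|v|\le(1-\theta/(4N_k))|Z_k|$. For every $B\ge1$, (7) then gives
$$\mathbb E_kf(Z_{k+1})\le e^{-B\theta/N_k}f(Z_k)+C_B\theta/N_k.\tag{10}$$
Indeed, if $|Z_k|$ exceeds a constant depending on $B$, the contraction gives (10) without its last term. Otherwise $f(Z_k)$ is bounded, and the last term absorbs the error.

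Let $\tau$ be the first $k\ge k_0$ with $|Z_k|>c_0N_k$, and put $\phi_k=\mathbb E[f(Z_k);\Omega,\tau\ge k]$. Iterating (10) gives
$$\phi_k\le C_B'+n^{C_D}\min\big(1,(2N_k/N_{k_0})^B\big).$$
Choose $B$ so large that $\phi_k=O(1)$ whenever $N_k\le n^{1/6}$. Then
$$\mathbb P(\Omega,\tau\le p)\le\sum_k\phi_ke^{-c_0N_k}\le C_De^{-ct},\qquad \mathbb P(\Omega,\tau\ge p,|V_p|>b)\le C_De^{-b}.$$
Since $V_p=t(s(it)-w)$, this proves (9). ∎

## 3. A central limit theorem in unpredictable directions

Let $u$ be a random unit vector in $\mathbb R^d$, where $d\to\infty$. Put $U=\sqrt d\,u$ and $Y_t=tU+B_t$, where $B$ is an independent standard Brownian motion in $\mathbb R^d$. Call $u$ *unpredictable* if
$$\mathbb E\big\|\mathbb E[u\mid Y_{t_d}]\big\|^2\to0\qquad\text{for every positive sequence }t_d\to0 .$$

**Proposition 7.** *Let $u$ be unpredictable. Let $x$ be centered, independent of $u$, and satisfy (Q) with $K$ fixed. Then for every $a\in\mathbb R$,*
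$$\mathbb E\big[e^{ia\langle x,U\rangle}\,\big|\,U\big]\to e^{-a^2/2}\quad\text{in probability}.$$

*Proof.* Take $x,U,B$ independent. Define
$$\Lambda(v)=\log\mathbb Ee^{\langle v,U\rangle},\qquad M=\nabla\Lambda,\qquad \Gamma=\nabla^2\Lambda .$$
Since $\|U\|$ is constant, Bayes' formula shows that the conditional law of $U$ given $(Y_{t'})_{t'\le t}$ is its original law tilted by $e^{\langle Y_t,U\rangle}$. This law has mean $M(Y_t)$ and covariance $\Gamma(Y_t)$.

Thus $M(Y_t)$ is a martingale of norm at most $\sqrt d$. By Itô's formula its quadratic variation is $\int\|\Gamma(Y_t)\|_F^2\,dt$. Hence
$$\int_0^\infty\mathbb E\|\Gamma(Y_t)\|_F^2\,dt\le d .$$
Let $\varepsilon=(\log d)^{-1/2}$. Choose $t\in[\varepsilon,2\varepsilon]$ with $\mathbb E\|\Gamma(Y_t)\|_F^2\le d/\varepsilon$, and write $Y=Y_t$.

Put $\gamma(v)=\operatorname{tr}\Gamma(v)/d=1-\|M(v)\|^2/d$, and define
$$H_1(v,x)=x^T\Gamma(v)x-\gamma(v),\qquad H_2(v,x)=\langle x,\nabla\gamma(v)\rangle=-\frac2d\langle x,\Gamma(v)M(v)\rangle .$$
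By (Q) and $\|M\|^2\le d$, for $j=1,2$,
$$\mathbb EH_j(Y,x)^2\le Cd^{-2}\,\mathbb E\|\Gamma(Y)\|_F^2\le C/(d\varepsilon).$$

We transfer this bound to points that depend on $x$. Given $(U,x)$, the law of $Y+ax$ has a density with respect to the law of $Y$. The second moment of this density is $e^{a^2\|x\|^2/t}$. By Cauchy–Schwarz,
$$\mathbb E\big[|H_j(Y+ax,x)|;\,\|x\|\le2\big]\le Ce^{2a^2\sqrt{\log d}}\,(d\varepsilon)^{-1/2}\to0,\tag{11}$$
uniformly for bounded $a$. Also $\mathbb P(\|x\|>2)\to0$.

The function $\ell(a)=\Lambda(Y+ax)-\Lambda(Y)$ is the logarithm of the moment generating function of $\langle x,U\rangle$ given $(x,Y)$. It satisfies $\ell(0)=0$, $\ell'(0)=\langle x,M(Y)\rangle$, and
$$\ell''(a)=\gamma(Y)+H_1(Y+ax,x)+\int_0^aH_2(Y+bx,x)\,db .$$
Unpredictability gives $\mathbb E\,\ell'(0)^2=\mathbb E\|M(Y)\|^2/d\to0$, and also $\gamma(Y)\to1$ in probability. With (11), we get $\ell(a)\to a^2/2$ in probability for each $a$.

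Every subsequence has a further subsequence along which this convergence holds almost surely for all rational $a$, and hence for all $a$ by convexity. The conditional laws then converge to $N(0,1)$. So $\langle x,U\rangle$ converges in distribution to $N(0,1)$.

Let $x'$ be an independent copy of $x$. The vector $(x-x')/\sqrt2$ satisfies (Q) with a larger constant, because $\mathbb E(x^TAx')^2=\|A\|_F^2/d^2$. The preceding conclusion therefore applies to it too. With $\varphi=\mathbb E[e^{ia\langle x,U\rangle}\mid U]$, we obtain
$$\mathbb E\varphi\to e^{-a^2/2},\qquad \mathbb E|\varphi|^2=\mathbb Ee^{ia\langle x-x',U\rangle}\to e^{-a^2}.$$
Thus $\varphi\to e^{-a^2/2}$ in $L^2$. ∎

## 4. Bulk eigenvectors are unpredictable

Write $X=(x_1,\dots,x_p)$, and let $I(\cdot\,;\cdot)$ denote mutual information. An *approximate eigenvector* is a measurable unit vector $u=u(X)\in\mathbb F^n$ such that $\|(S-E)u\|\to0$ in probability.

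**Proposition 8.** *Let $u$ be an approximate eigenvector, and let $Y$ be a random variable with $I(X;Y)=o(n)$. Let $v^\circ\in\mathbb F^n$ and $c\in\mathbb F^p$ be functions of $Y$, both of norm at most one. Suppose $c$ has at most $b_n$ nonzero entries, where $b_n=o(n)$ is deterministic. Then $v=v^\circ+\sum_lc_lx_l$ satisfies $v^*u\to0$ in probability.*

*Proof.* Fix $L\ge1$. Since $\|S\|$ is tight, it suffices to prove convergence on the event $\|S\|\le L$.

**Step 1: find a vector about which $Y$ says little.** Let $\pi$ be a uniform permutation of $\{1,\dots,p\}$, independent of $(X,Y)$. Define
$$T_k=\sum_{j\le k}x_{\pi(j)}x_{\pi(j)}^*,\qquad v_k=\mathbf 1_{\|T_k\|\le L}\Big(v^\circ+\sum_{j\le k}c_{\pi(j)}x_{\pi(j)}\Big),$$
and $H_k=(Y,\pi,x_{\pi(1)},\dots,x_{\pi(k)})$. Then $\|v_k\|\le1+\sqrt L$ and $v_k^*T_kv_k\le C_L$.

The vectors $x_{\pi(j)}$ are i.i.d. and independent of $\pi$. The chain rule therefore gives
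$$\sum_kI(x_{\pi(k)};H_{k-1})=I(X;Y).$$
Moreover, the events $\{\|T_{k-1}\|\le L<\|T_k\|\}$ are disjoint. Let $r=\lceil\sqrt{n(1+I(X;Y))}\,\rceil=o(n)$. By averaging, there is a deterministic $k\in(p-r,p]$ such that
$$I(x_{\pi(k)};H_{k-1})+\mathbb P(\|T_{k-1}\|\le L<\|T_k\|)\to0 .$$
Fix this $k$ and write $x=x_{\pi(k)}$. We have two facts.

- **(i)** By Pinsker's inequality, the law of $(x,H_{k-1})$ is within $o(1)$ in total variation of the product of its marginals.
- **(ii)** Since $\mathbb P(c_{\pi(k)}\ne0)\le b_n/p$, we have $\mathbb P(v_k\ne v_{k-1})\to0$.

**Step 2: a quadratic inequality.** Fix $\delta\in(0,1)$. Put $z=E+i\delta$, $w=\mathfrak m_y(z)$, $R=(T_{k-1}-z)^{-1}$ and $\phi=(T_k-z)^{-1}v_k$. For a bounded deterministic sequence $\omega\in\mathbb C$, let
$$\chi=\frac{Rv_{k-1}}{1+w}+\omega v_{k-1}.$$
This vector is a function of $H_{k-1}$. For fixed $L$ and $\delta$, both $\phi$ and $\chi$ are uniformly bounded.

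By (2) and Theorem 2, $x^*Rx-w\to0$ in probability. By (i) and (2), $\sqrt n\,x^*Rv_{k-1}$ is tight. The Sherman–Morrison formula and (ii) now give, in probability,
$$\|\phi-Rv_{k-1}\|\to0,\qquad \sqrt n\,x^*(\phi+\omega v_k)-\sqrt n\,x^*\chi\to0.\tag{12}$$
For $t\ge0$ and $M>0$ we have $\min(t,M)\ge t-t^2/M$. By (12), (i) and (2), for each fixed $M$,
$$n\,\mathbb E|x^*(\phi+\omega v_k)|^2\ge\mathbb E\min(n|x^*\chi|^2,M)-o(1)\ge\mathbb E\|\chi\|^2-\frac{C\,\mathbb E\|\chi\|^4}M-o(1).$$

The matrix $T_k$ and the vectors $v_k,\phi$ are unchanged when $\pi(1),\dots,\pi(k)$ are reordered. So all $k$ summands of $T_k$ contribute equally to the left side of the next display. Letting $M\to\infty$, and using (12) and $k/n-y\to0$, we obtain
$$\mathbb E\,(\phi+\omega v_k)^*T_k(\phi+\omega v_k)\ge y\,\mathbb E\Big\|\frac\phi{1+w}+\omega v_k\Big\|^2-o(1).\tag{13}$$

**Step 3: a resolvent bound independent of $\delta$.** Let $G=v_k^*\phi$ and $g=\mathbb EG$. From $T_k\phi=v_k+z\phi$ we get
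$$\phi^*T_k\phi=\operatorname{Re}G+E\|\phi\|^2,\qquad \delta\|\phi\|^2=\operatorname{Im}G,\qquad v_k^*T_k\phi=\|v_k\|^2+zG .$$
Equation (1), and the imaginary part of (1) multiplied by $w$, give
$$z-\frac y{1+w}=-\frac1w,\qquad E-\frac y{|1+w|^2}=-\delta\,\frac{\operatorname{Re}w}{\operatorname{Im}w}.$$
Expanding (13) and substituting these identities yields
$$2\operatorname{Re}\frac{\bar\omega g}{w}\le\operatorname{Re}g-\frac{\operatorname{Re}w}{\operatorname{Im}w}\operatorname{Im}g+C_L(|\omega|+|\omega|^2)+o(1).$$
Because $E$ is in the bulk, $|w|\asymp\operatorname{Im}w\asymp1$ uniformly in $\delta$. The first two terms on the right therefore total at most $C_0|g|$, for a constant $C_0\ge1$. Choose $\omega$ with $|\omega|=C_0|w|$ and $\bar\omega g/w=C_0|g|$. This gives $\limsup_n|g|\le C_L$, with $C_L$ independent of $\delta$. Consequently
$$\limsup_n\ \mathbb E\,\delta^2\|\phi\|^2\le C_L\delta.\tag{14}$$

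**Step 4: return to $S$.** On the event $\|S\|\le L$,
$$\|v-v_k\|^2\le L\sum_{j>k}|c_{\pi(j)}|^2,\qquad \|(S-T_k)u\|^2\le L\sum_{j>k}|x_{\pi(j)}^*u|^2 .$$
The averages of the right sides over $\pi$ are at most $Lr/p$ and $L^2r/p$, and both tend to zero. Moreover,
$$|u^*v_k|=|u^*(T_k-z)\phi|\le\big(\delta+\|(T_k-E)u\|\big)\|\phi\| .$$
With (14), this gives $\limsup_n\mathbb P(|v^*u|>\varepsilon,\ \|S\|\le L)\le C_L\delta/\varepsilon^2$ for each $\varepsilon>0$. Let $\delta\to0$. ∎

**Corollary 9.** *Let $u$ be an approximate eigenvector.*

*(a) The vector $u$, viewed in $\mathbb R^d$, is unpredictable.*

*(b) If $b_n=o(n)$, then $\max_{|B|\le b_n}\sum_{l\in B}|x_l^*u|^2\to0$ in probability.*

*Proof.* (a) Comparing $N(tU,tI)$ with $N(0,tI)$ gives $I(X;Y_t)\le td/2$. This is $o(n)$ when $t\to0$. Apply Proposition 8 with $c=0$ and $v^\circ=\mathbb E[u\mid Y_t]$. Then $\mathbb E\|v^\circ\|^2=\mathbb E\operatorname{Re}(v^\circ)^*u\to0$.

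(b) We may assume that $b_n$ is a positive integer. Take a $\frac12$-net of the unit sphere in each $b_n$-dimensional coordinate subspace of $\mathbb F^p$. The union of these nets can be chosen with at most $\binom p{b_n}5^{\beta b_n}=e^{o(n)}$ elements. Let $Y=c$ be an element that maximizes $|\sum_l\bar c_lx_l^*u|$. Then $I(X;Y)=o(n)$, and the maximum in (b) is at most $4|\sum_l\bar c_lx_l^*u|^2$. Apply Proposition 8 with $v^\circ=0$. ∎

## 5. Proof of Theorem 1

Throughout this section $z=E+\zeta/n$ with $\zeta\in\mathbb C\setminus\mathbb R$, and a prime denotes $\partial_\zeta$.

Order the points $a_j=n(\lambda_j-E)$ by increasing absolute value, and choose corresponding orthonormal eigenvectors $u_j\in\mathbb F^n$ measurably. Then $s(\zeta)=\sum_j(a_j-\zeta)^{-1}$. By Theorem 2, $a_j/n\to0$ in probability for each fixed $j$. Hence every fixed unit linear combination of $u_1,\dots,u_J$ is an approximate eigenvector.

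For $t\ge1$,
$$\#\{j:|a_j|\le t\}\le2t\operatorname{Im}s(it),\qquad \sum_{|a_j|>t}\frac1{1+a_j^2}\le\frac2t\operatorname{Im}s(it).\tag{15}$$
Taking $t=\sqrt J$ and using Proposition 6 gives
$$\lim_{J\to\infty}\limsup_n\ \mathbb P\Big(\sum_{j>J}\frac1{1+a_j^2}>\varepsilon\Big)=0\qquad(\varepsilon>0).\tag{16}$$
All of this also holds for $S_{p-1}$, whose corresponding objects we denote by $s^-,a_j^-,u_j^-$.

Let $g\sim N(0,I_d/d)$ be independent of $X$, viewed as a vector in $\mathbb F^n$. Put $\hat S=S_{p-1}+gg^*$. Define
$$q(\zeta)=x_p^*(S_{p-1}-z)^{-1}x_p,\qquad Q(\zeta)=x_p^*(S-z)^{-1}x_p .$$
Let $\hat q,\hat Q,\hat s$ be the functions $q,Q,s$ with $x_p$ replaced by $g$. By Sherman–Morrison,
$$Q=1-\frac1{1+q},\qquad s=s^--\frac{q'}{1+q},\tag{17}$$
and likewise with hats. For fixed nonreal $\zeta_1,\dots,\zeta_k$, put $\Pi=\prod_is(\zeta_i)$ and $\hat\Pi=\prod_i\hat s(\zeta_i)$. A subscript $i$ on these products means that the $i$-th factor is omitted.

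**Step 1: moments with one Gaussian vector.** By (3) and (17), both $|s-s^-|$ and $|\hat s-s^-|$ are at most $1/|\operatorname{Im}\zeta|$. So Proposition 6 also holds for $s^-$ and $\hat s$. The moment inequality for Gaussian quadratic forms gives, for $1\le t\le n^{1/16}$,
$$\|\hat q(it)-s_*\|_r\le C_r\big\|(\operatorname{Im}s^-(it)/t)^{1/2}\big\|_r+C_r/t\le C_r't^{-1/2}.$$
We have $|1+s_*|\ge\operatorname{Im}s_*\ge c$ and $|\hat Q(in)|\le\|g\|^2$. Hence Lemma 5 applies to the Herglotz function $\hat Q$.

Put $Q_*=s_*/(1+s_*)$. By (1), $yQ_*=1+Es_*$. From the identity $\hat Q-Q_*=(\hat q-s_*)(1-\hat Q)/(1+s_*)$ we obtain
$$\|\hat Q(it)-Q_*\|_r\le C_rt^{-1/2}\qquad(1\le t\le n^{1/32}).\tag{18}$$
By (4) and conjugation, all moments of $s,\hat s,\hat Q$ are bounded locally uniformly on $\mathbb C\setminus\mathbb R$.

**Step 2: replacement in distribution.** We have
$$q(\zeta)=s^-(\zeta)+\sum_j\frac{n|x_p^*u_j^-|^2-1}{a_j^--\zeta}.$$
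By (2), the part of this sum with $j>J$ has conditional second moment at most $C_\zeta\sum_{j>J}(1+(a_j^-)^2)^{-1}$ given $\mathcal F_{p-1}$. By (16), it tends to zero in probability as $n\to\infty$ and then $J\to\infty$. The same holds for the corresponding parts of $q',\hat q,\hat q'$.

Fix $J$. Apply Corollary 9(a) to $S_{p-1}$, and then Proposition 7, for each fixed unit combination of $u_1^-,\dots,u_J^-$. This shows that the conditional characteristic function of $(\sqrt n\,x_p^*u_j^-)_{j\le J}$ given $\mathcal F_{p-1}$ converges pointwise in probability to that of a standard Gaussian vector in $\mathbb F^J$. That Gaussian law is exactly the conditional law of $(\sqrt n\,g^*u_j^-)_{j\le J}$.

The variables $s^-(\zeta)$ and $(a_j^--\zeta)^{-1}$ are tight and $\mathcal F_{p-1}$-measurable. It follows that $(s^-,q,q')$ and $(s^-,\hat q,\hat q')$, evaluated at finitely many nonreal points, are tight and have the same limit laws along subsequences.

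By Step 1, $1/(1+\hat q(\zeta))$ is tight. So the maps in (17) are continuous almost surely under each such limit law. Therefore $(s,Q)$ and $(\hat s,\hat Q)$ have the same finite-dimensional limit laws along subsequences. In particular, by the moment bounds,
$$\mathbb E\Pi-\mathbb E\hat\Pi\to0.\tag{19}$$

**Step 3: uniform integrability.** We have no bound on the higher moments of $Q$. We show instead that $|\Pi|\operatorname{Im}Q(i)$ is uniformly integrable.

Let $Q_l(\zeta)=x_l^*(S-z)^{-1}x_l$, so that $Q=Q_p$ and
$$\frac1n\sum_{l=1}^pQ_l(\zeta)=1+z\,s(\zeta).\tag{20}$$
For every set $B$ of indices,
$$\frac1n\sum_{l\in B}\operatorname{Im}Q_l(i)\le\sum_{j\le J}\sum_{l\in B}|x_l^*u_j|^2+\|S\|\sum_{j>J}\frac1{1+a_j^2}.$$
Let $b_n=o(n)$. By Corollary 9(b), (16) and the tightness of $\|S\|$, the maximum of the left side over $|B|\le b_n$ tends to zero in probability.

Let $M_n\to\infty$ and $B=\{l:\operatorname{Im}Q_l(i)>M_n\}$. By (20), $|B|\le n/\sqrt{M_n}$ with probability tending to one. By exchangeability,
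$$\mathbb E\big[|\Pi|\operatorname{Im}Q(i);\ \operatorname{Im}Q(i)>M_n\big]=\mathbb E\Big[|\Pi|\,\frac1p\sum_{l\in B}\operatorname{Im}Q_l(i)\Big].$$
The last integrand tends to zero in probability, and by (20) it is bounded in $L^2$. So the expectation tends to zero. Since $M_n\to\infty$ was arbitrary and $\Pi$ is bounded in $L^2$, uniform integrability follows.

By (4), $(Q(\zeta)-Q(it))\Pi$ is then uniformly integrable for fixed $\zeta$ and $t$.

**Step 4: eliminating $\hat Q$.** Fix $t\ge1$. Steps 2 and 3, then exchangeability and (20), and finally (19), give
$$y\,\mathbb E\big[(\hat Q(\zeta)-\hat Q(it))\hat\Pi\big]=y\,\mathbb E\big[(Q(\zeta)-Q(it))\Pi\big]+o(1)=E\cdot\mathbb E\big[(\hat s(\zeta)-\hat s(it))\hat\Pi\big]+o(1).$$
By (18) and Proposition 6, $\|y\hat Q(it)-1-E\hat s(it)\|_2\le Ct^{-1/2}$. Letting $n\to\infty$ and then $t\to\infty$, we obtain
$$\mathbb E\big[(y\hat Q(\zeta)-1-E\hat s(\zeta))\,\hat\Pi\big]\to0.\tag{21}$$
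The expressions in (19) and (21) are holomorphic in their spectral parameters and locally uniformly bounded. By Montel's theorem they converge locally uniformly, together with all their derivatives.

**Step 5: the loop equations.** Let $\hat R=(\hat S-z)^{-1}$, and let $\hat R_i$ be the same resolvent at $\zeta_i$. Write $\hat Q(\zeta)\hat\Pi=\sum_a\bar g_a(\hat Rg)_a\hat\Pi$ and use Gaussian integration by parts, $\mathbb E[\bar g_aF]=n^{-1}\mathbb E[\partial_{g_a}F]$.

In the real case $\partial_{g_a}\hat S=e_ag^T+ge_a^T$. In the complex case the Wirtinger derivative is $\partial_{g_a}\hat S=e_ag^*$. In both cases,
$$\frac1n\,g^*\hat R^2g=\hat Q'(\zeta),\qquad \frac1{n^2}\,g^*\hat R_i^2\hat Rg=\partial_{\zeta_i}\frac{\hat Q(\zeta)-\hat Q(\zeta_i)}{\zeta-\zeta_i}.$$
We obtain the exact identity
$$\mathbb E\Big[\Big(\hat Q(1+\hat s)-\hat s+\big(\tfrac2\beta-1\big)\hat Q'\Big)(\zeta)\,\hat\Pi+\frac2\beta\sum_i\partial_{\zeta_i}\frac{\hat Q(\zeta)-\hat Q(\zeta_i)}{\zeta-\zeta_i}\,\hat\Pi_i\Big]=0 .$$

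Multiply by $y$. Each occurrence of $\hat Q$ is linear and is multiplied by a product of values of $\hat s$. So (21) and its derivatives let us replace $y\hat Q$ by $1+E\hat s$, and (19) and its derivatives let us remove the hats. Near $\zeta_i=\zeta$, the divided differences are controlled by Cauchy's formula.

By (1), the polynomial $(1+Es)(1+s)-ys$ has roots $s_*$ and $\bar s_*$. It therefore equals $E\,[(s-\operatorname{Re}s_*)^2+\rho_*^2]$, where $\rho_*=\operatorname{Im}s_*=\pi\varrho_y(E)$. Dividing by $E$, we get, locally uniformly,
$$\mathbb E\Big[\Big((s-\operatorname{Re}s_*)^2+\rho_*^2+\big(\tfrac2\beta-1\big)s'\Big)(\zeta)\,\Pi+\frac2\beta\sum_i\partial_{\zeta_i}\frac{s(\zeta)-s(\zeta_i)}{\zeta-\zeta_i}\,\Pi_i\Big]\to0 .$$
By taking linear combinations over subsets of $\{\zeta_1,\dots,\zeta_k\}$, the same holds with each factor $s(\zeta_j)$ in the products replaced by $s(\zeta_j)-\operatorname{Re}s_*$. After rescaling, this is the hypothesis of Theorem A for
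$$\sigma_n(\zeta)=\frac{s(\zeta/\rho_*)-\operatorname{Re}s_*}{\rho_*}=\sum_j\frac1{\rho_*a_j-\zeta}-\frac{\operatorname{Re}s_*}{\rho_*}.$$

Hence the points $\rho_*a_j=\pi n\varrho_y(E)(\lambda_j-E)$ converge to $\mathrm{Sine}_\beta$ with intensity $1/\pi$. Dividing by $\pi$ gives the first claim of Theorem 1. By (15) and Proposition 6, the number of points in any bounded interval has bounded moments of all orders. So the correlation measures converge too. ∎
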